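\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\G}{\mathcal G}
\newcommand{\Lh}{\mathcal L}
\newcommand{\Eh}{\mathcal E}
\newcommand{\Fh}{\mathcal F}
\newcommand{\Oh}{\mathcal O}
\newcommand{\Zh}{\mathcal Z}
\newcommand{\Cs}{\mathrm C^*}
\newcommand{\tr}{\preccurlyeq}
\newcommand{\inn}{\operatorname{int}}
\newcommand{\supp}{\operatorname{supp}}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{nota}[theorem]{Notation}
\newtheorem{rem}[theorem]{Remark}
\begin{document}

\title[Diagonals and $\Zh$-stability]{Finite-dimensional diagonals and $\Zh$-stability\\ of nuclear $\Cs$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a separable nuclear $\Cs$-algebra containing a $\Cs$-diagonal whose spectrum has finite covering dimension. We show that $A$ absorbs the Jiang--Su algebra $\Zh$ if and only if it has no elementary subquotients. Equivalently, a twisted $\Cs$-algebra of an amenable principal \'etale groupoid with finite-dimensional unit space is $\Zh$-stable exactly when no orbit has an isolated point. Nothing is assumed about simplicity, units, traces, growth or comparison.

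In the simple, unital, nonelementary case, such algebras are therefore classified by $\mathrm K$-theory and traces. The theorem applies to free amenable actions of arbitrary countable groups and to foliations without holonomy. It also shows that the counterexamples of Villadsen, R{\o}rdam and Toms have no diagonal with finite-dimensional spectrum.
\end{abstract}

\maketitle

\section{Introduction}

The classification of nuclear $\Cs$-algebras applies to algebras which absorb the Jiang--Su algebra $\Zh$, so one wants to know which naturally occurring algebras do. There are now strong abstract criteria. In the simple unital case, Winter \cite{Win} derived $\Zh$-stability from finite nuclear dimension. Two recent preprints derive it from strict comparison for simple nuclear algebras \cite{OAI1}, and from finite nuclear dimension for algebras without elementary subquotients \cite{OAI2}. Each criterion starts from a regularity property which has to be verified by other means.

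Many concrete algebras contain a $\Cs$-diagonal, that is, they come from a twisted principal \'etale groupoid. The basic example is $\mathcal C(X)\subset\mathcal C(X)\rtimes\Gamma$ for a free action. When $X$ is infinite-dimensional, such an algebra can be simple and nuclear without being $\Zh$-stable \cite{GK}. This leaves the question whether a simple nuclear algebra can fail to be $\Zh$-stable when its diagonal has finite-dimensional spectrum.

For free minimal actions of amenable groups on compact spaces, this question was answered in stages: for $\mathbb Z$ in \cite{TW2}, for $\mathbb Z^d$ in \cite{Sza}, and for larger classes through almost finiteness \cite{Ker,KS,KN}. Glasner and Liu \cite{GL} recently treated all countably infinite amenable groups, and theirs is the closest earlier result. Amenable actions of many nonamenable groups are covered by \cite{GGKN}. For general groupoids, the results I know of need a further hypothesis, such as finite dynamic asymptotic dimension \cite{GWY}, finite diagonal dimension \cite{LLW}, almost elementariness \cite{MW} or polynomial growth \cite{EFR}. To my knowledge the question was open even for untwisted minimal groupoids over the Cantor set.

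Theorem~\ref{main} settles it, and does so without simplicity. A separable nuclear $\Cs$-algebra with a diagonal of finite-dimensional spectrum is $\Zh$-stable unless it has an elementary subquotient. Since these algebras satisfy the UCT, the simple, unital, nonelementary ones are classifiable (Corollary~\ref{classif}). Corollaries~\ref{actions} and \ref{foliations} give the consequences for group actions and foliations.

The strategy is that of \cite{Win}. There one first builds an almost central order zero map whose remainder is small only on average. One then absorbs the remainder using a comparison property which may have very poor constants. The poor constants and the colours of a completely positive approximation do no harm, because each colour is given its own corner of an auxiliary matrix factor. In \cite{Win} the two ingredients come from pureness and locally finite nuclear dimension. Here both are extracted from amenability of the groupoid. Traces are replaced by a relation of mass transport along orbits, so the finite, infinite and mixed cases are treated together. As in \cite[4.11]{Win}, a geometric series turns a crude estimate into a sharp one.

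Several other ideas are borrowed. That amenability alone forces a comparison property with a fixed loss is the discovery of \cite[Theorem~B]{GL}, for actions of amenable groups on zero-dimensional spaces. Proposition~\ref{round} is a groupoid counterpart, proved here directly. Removing cycles from fractional matchings is classical; see \cite{BKS} for its use in measurable combinatorics. The general position lemma goes back to Lindenstrauss \cite{Lin}, and the selection of tiles is in the spirit of \cite{CFW}. Moving one tower to a nearly identical one is a groupoid form of arguments of Kerr \cite{Ker} and of Matui and Sato \cite{MS}.

Section~\ref{prelim} fixes notation and recalls a criterion for $\Zh$-stability. Section~\ref{tame} introduces a class of sets which stands in for the clopen ones. Comparison is proved in Section~\ref{comparison}, large order zero maps are built in Section~\ref{cones}, and their remainders are absorbed in Section~\ref{drop}. Section~\ref{result} contains the theorem and its corollaries.

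\section{Preliminaries}\label{prelim}

This section collects what we need about groupoid $\Cs$-algebras and $\Zh$-stability.

\begin{nota}\label{groupoid}
A $\Cs$-diagonal is a Cartan subalgebra whose pure states have unique state extensions. By \cite{Kum,Ren}, the separable $\Cs$-algebras with a diagonal are exactly the pairs
\[
\mathcal C_0(X)\subset A=\Cs_r(\G,\Lh).
\]
Here $\G$ is a second countable, locally compact, Hausdorff, principal \'etale groupoid with unit space $X$, and $\Lh$ is a Fell line bundle over $\G$.

We write $(x,y)$ for the unique arrow from $y$ to $x$, if there is one. For $M\subset\G$ put $Mz=\{x:(x,z)\in M\}$, and call $M$ symmetric if $M=M^{-1}$. If $M$ is relatively compact, then $|Mz|$ is bounded in $z$. If $M$ is compact and some open bisections contain all arrows of $M$ with source $z_0$, then they contain all arrows of $M$ with source near $z_0$. An open bisection $S$ induces a homeomorphism $\alpha_S:s(S)\to r(S)$.

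Each orbit $\Oh$ gives an irreducible representation $\pi_\Oh$ on $\ell^2(\Oh)$, and $\|a\|=\sup_\Oh\|\pi_\Oh(a)\|$. After trivializing $\Lh$ over $\Oh$, we write $a(x,y)$ for the matrix entries of $\pi_\Oh(a)$.

We call $\G$ \emph{recurrent} if no orbit has an isolated point in its relative topology. In other words, an open set which meets an orbit meets it in an infinite set.
\end{nota}

\begin{rem}\label{amenable}
$A$ is nuclear if and only if $\G$ is amenable \cite{Tak}. After a normalization, amenability \cite[Section~5.6]{BO} says the following. For every compact $K\subset\G$ and $\eta>0$ there is $p\in\mathcal C_c(\G)_+$ such that $\sum_zp(x,z)\le1$ for all $x$, with equality for $x\in r(K)\cup s(K)$, and
\[
\sum_z|p(x,z)-p(y,z)|\le\eta\qquad\text{for }(x,y)\in K.
\]
\end{rem}

\begin{nota}\label{towers}
A \emph{tower} consists of an open base $V\subset X$, a finite set $T$, open bisections $S_t$ $(t\in T)$ with source $V$ and pairwise disjoint ranges, and continuous sections $u_t$ of $\Lh$ over $S_t$ of modulus one. We write $tz=\alpha_{S_t}(z)$. Any finite subset of the orbit of $z_0$ has the form $Tz_0$ for a tower over a neighbourhood of $z_0$.

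With $A_V=\overline{\mathcal C_c(V)A\,\mathcal C_c(V)}$, a tower defines a $*$-homomorphism
\[
\iota:M_T\otimes A_V\to A,\qquad e_{tt'}\otimes b\mapsto u_tbu_{t'}^*.
\]
For $a\in\mathcal C_c(\G,\Lh)$, let $a^T(z)_{tt'}$ be the coefficient of $a$ at $(tz,t'z)$ with respect to $u_tu_{t'}^*$. Then $a^T\in M_T(\mathcal C_b(V))$ is a multiplier of $M_T\otimes A_V$.

Suppose $a$ is supported in a symmetric set $K$. Call $t$ \emph{interior} if $K(tz)\subset Tz$ for all $z\in V$. For such $t$ we have $au_tb=\sum_{t'}u_{t'}a^T_{t't}b$ for $b\in A_V$, and likewise for $a^*$. Hence
\begin{equation}\label{commutator}
[a,\iota(c)]=\iota([a^T,c])
\end{equation}
whenever $c\in M_T\otimes A_V$ is diagonal and vanishes at all indices which are not interior.
\end{nota}

\begin{prop}\label{criterion}
Suppose that for every $n$, every finite set $\Fh\subset\mathcal C_c(\G,\Lh)$ of contractions and every $\varepsilon>0$ there are a c.p.c.\ order zero map $\varphi:M_n\to A$ and a contraction $v\in A$ such that $\varphi(e_{11})v=v$ and
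\[
(\varphi(1)+v^*v)a=a,\qquad\|[\varphi(x),a]\|\le\varepsilon\|x\|,\qquad\|[v,a]\|\le\varepsilon
\]
for $a\in\Fh$ and $x\in M_n$. Then $A$ is $\Zh$-stable.
\end{prop}

\begin{proof}
We obtain $\varphi$ and $v$ in $F(A)=(A_\omega\cap A')/A^\perp$ with
\[
1-\varphi(1)=v^*v\precsim(\varphi(e_{11})-\tfrac12)_+.
\]
The existence of such a c.p.c.\ order zero map $M_n\to F(A)$ for every $n$ implies $\Zh$-stability for separable $A$. See \cite[Section~2]{RT}, or \cite[1.14]{Win} in the unital case.
\end{proof}

\section{Tame sets and transport}\label{tame}

From here until Section~\ref{result} we assume that $\G$ is amenable and that $\dim X\le d<\infty$, and we put $m=2^{d+1}$. When $d=0$, the tame sets defined below are just the compact open sets.

\begin{lemma}\label{position}
$X$ has a base $(U_\nu)_{\nu\in\mathbb N}$ of relatively compact open sets such that, for every orbit $\Oh$, there are at most $d$ pairs $(\nu,y)\in\mathbb N\times\Oh$ with $y\in\partial U_\nu$.
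\end{lemma}

\begin{proof}
Choose relatively compact open sets $V_\nu$, $V_\nu'$ with $\overline{V_\nu}\subset V_\nu'$, such that any open sets $U_\nu$ with $V_\nu\subset U_\nu\subset V_\nu'$ form a base. Consider sequences $(f_\nu)$ of real continuous functions on the one-point compactification of $X$ with $f_\nu>0$ on $\overline{V_\nu}$ and $f_\nu<0$ off $V'_\nu$. They form a completely metrizable space.

Fix indices $\nu_0,\dots,\nu_d$, a compact set $C$, and open bisections $S_0,\dots,S_d$ whose sources contain $C$, such that the sets $\{\nu_i\}\times\alpha_{S_i}(C)$ are pairwise disjoint. The condition that
\[
(f_{\nu_i}\circ\alpha_{S_i})_{i=0}^d:C\to\mathbb R^{d+1}
\]
omits $0$ is open. It is also dense. Indeed, since $\dim C\le d$, any map $C\to\mathbb R^{d+1}$ can be approximated by maps omitting $0$ \cite[Chapter~VI]{HW}, and by disjointness and Tietze's theorem the coordinates can be perturbed independently.

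Countably many such conditions account for all $(d+1)$-tuples of distinct pairs $(\nu_i,y_i)$ with the $y_i$ in one orbit. By Baire's theorem some sequence satisfies them all. Put $U_\nu=\{f_\nu>0\}$.
\end{proof}

\begin{defn}
A set $B\subset X$ is \emph{tame} if it is relatively compact and every $x\in X$ has a neighbourhood in which $B$ agrees with a Boolean combination of finitely many sets $\alpha_S(U_\nu\cap s(S))$, where the $S$ are open bisections with $x\in r(S)$.

A subset of $\G$ is tame if it is a finite union of sets $S\cap s^{-1}(B)$, where $S$ is an open bisection and $B$ is tame with $\overline B\subset s(S)$. A function on $X$ or $\G$ is tame if it has finite range and its nonzero level sets are tame. A map along orbits is tame if its graph is.
\end{defn}

Tame sets are closed under finite unions, intersections and differences. Tame subsets of $\G$ are also closed under products and inverses, and have tame ranges and sources. For these statements, note that two open bisections agree on a relatively clopen part of their common source. Every compact subset of $X$ or $\G$ has arbitrarily small tame open neighbourhoods.

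\begin{lemma}\label{basic}
\begin{enumerate}
\item The boundary of a tame set $B\subset X$ meets the orbits in a bounded number of points.
\item If finitely many tame sets cover each point of $X$ at most twice, then their closures cover each point at most $m$ times.
\item Let $M\subset\G$ be relatively compact. Every tame set in $X$ has a finite partition into tame sets, none of which contains distinct points $x,y$ with $(x,y)\in M$.
\item Suppose a compact set $W\subset X$ meets each orbit in at most $q$ points, and $M\subset\G$ is compact. Then $W$ has an open neighbourhood $N$ with $|N\cap Mx|\le q$ for all $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By compactness, $\partial B$ lies in finitely many sets $\alpha_S(\partial U_\nu\cap s(S))$.

(2) Fix $x$. The set $\alpha_S(U_\nu\cap s(S))$ contains or misses a neighbourhood of $x$, unless $y=\alpha_S^{-1}(x)$ lies in $\partial U_\nu$. In that case its germ at $x$ depends only on $(\nu,y)$, because $\G$ is principal and \'etale. So there are at most $d$ nontrivial germs. They cut a small neighbourhood of $x$ into at most $2^d$ nonempty pieces, and within that neighbourhood each of our sets is a union of pieces. Each piece lies in at most two of the sets.

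(3) The image of the compact set $\overline M\setminus X$ in $X\times X$ misses the diagonal. Hence any partition into sufficiently small tame sets will do.

(4) Otherwise there are points $x_n$, each the source of $q+1$ distinct arrows of $M$ whose ranges approach $W$. Pass to a subsequence along which these arrows converge. The limits are distinct, since $s$ is locally injective. Their ranges are $q+1$ points of $W$ in one orbit, a contradiction.
\end{proof}

\begin{rem}\label{rules}
We shall use the following consequence without further comment. Fix a tame $M\subset\G$ and finitely many tame functions. By \ref{basic}(3) we may add a tame colouring which takes distinct values on each set $Mx$, and so orders it. The values of all these functions on $Mx$, and on the arrows between its points, form the \emph{view} from $x$. There are finitely many possible views, and they divide any tame set into tame sets. Therefore anything defined on a tame set by a rule depending only on the view is tame.

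In particular, call a family of finite sets $F_{z,t}$, with $z\in X$ and $t$ in a finite set, \emph{tame} if $\{(x,z):x\in F_{z,t}\}$ is tame for each $t$. Such a family splits into finitely many tame subfamilies, each consisting of pairwise disjoint sets. A greedy procedure which treats these subfamilies one after the other has a tame outcome. For instance, every tame family has a tame maximal disjoint subfamily.
\end{rem}

\begin{defn}
For nonnegative tame functions $f,g$ on $X$, write $f\tr g$ if there is a nonnegative tame function $w$ on $\G$ with
\[
\sum_yw(y,x)=f(x)\quad\text{and}\quad\sum_xw(y,x)\le g(y).
\]
We think of $w(y,x)$ as mass sent from $x$ to $y$. In such relations, sets stand for their indicator functions.
\end{defn}

The relation $\tr$ is implied by $\le$, and it is compatible with sums and positive scalars. It is transitive: if $w$ and $w'$ witness $f\tr g$ and $g\tr h$, then $\sum_yw'(u,y)w(y,x)/g(y)$ witnesses $f\tr h$. If $Q\tr cO$ for sets $Q,O$ and some $c>0$, then an orbit which meets $Q$ in an infinite set also meets $O$ in an infinite set.

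\begin{lemma}\label{tiles}
Let $K\subset\G$ be tame and $\eta>0$. There are $N\in\mathbb N$ and a tame family of finite sets, called \emph{tiles} and counted with multiplicity, such that:
\begin{enumerate}
\item every point lies in at most $N$ tiles;
\item for $(x,y)\in K$, at least $(1-\eta)N$ tiles contain both $x$ and $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $p$ as in \ref{amenable} for $\overline K$ and $\eta$. Then $\sum_z\min(p(x,z),p(y,z))\ge1-\eta/2$ for $(x,y)\in K$. For large $N$ there is a tame function $0\le p'\le p$, with values in $N^{-1}\mathbb Z$, such that $\sum_z(p-p')(x,z)\le\eta/4$ for all $x$. Put $F_{z,t}=\{x:Np'(x,z)\ge t\}$ for $1\le t\le N$.
\end{proof}

\section{Amenability and comparison}\label{comparison}

We now turn a transport of mass into a map, and the map into a Cuntz subequivalence. Each step loses a constant factor which depends at most on $d$.

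\begin{prop}\label{round}
Let $E,O\subset X$ be tame with $E\tr\frac13O$. Then there is a tame map $\kappa:E\to O$ under which every point has at most two preimages.
\end{prop}

\begin{proof}
Let $w$ witness the hypothesis. Regard $w$ as a weight on the edges of a bipartite graph, with a copy of $E$ on the left and a copy of $O$ on the right. The edges are the arrows of $K=\{w>0\}$. Take tiles for $K$ and $\eta=1/4$. A tile determines a set of vertices, namely the left and right copies of its points. Let $\ell$ bound the sizes of these sets.

We first remove all cycles of length at most $\ell$. Treat these cycles greedily, as in \ref{rules}. When we come to a cycle whose edges all still have positive weight, let $c$ be the least weight on it. Alternately subtract and add $c$ around the cycle, in such a way that an edge of weight $c$ disappears. This keeps the weights nonnegative, preserves the total weight at each vertex, and creates no new edge. At the end, the edges of positive weight form a tame graph $H$ in which every tile spans a forest. No weight exceeds $1/3$, so every left vertex has degree at least $3$ in $H$.

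Within each tile, root every tree at its first vertex and direct its edges towards the root. An edge of $H$ lies in at least $3N/4$ tiles, so one of its two directions occurs in more than $N/3$ tiles. Give the edge such a direction, choosing left to right if both qualify. A vertex lies in at most $N$ tiles and has at most one outgoing edge in each. Hence at most two edges of $H$ leave any vertex.

Every left vertex $x$ therefore has an incoming edge. Let $\kappa(x)$ be the initial vertex of the first one. A right vertex is chosen at most twice, because it has at most two outgoing edges.
\end{proof}

\begin{prop}\label{cuntz}
Let $E,O\subset X$ be tame with $E\tr\frac13O$, and let $O^+\supset\overline O$ be open. Then there are $b_1,\dots,b_m\in\mathcal C_c(O^+)A$ such that $\chi=\sum_lb_l^*b_l$ belongs to $\mathcal C_c(X)$, satisfies $0\le\chi\le1$, and equals $1$ on $E$.
\end{prop}

\begin{proof}
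Take $\kappa$ from \ref{round}. Partition $E$ into tame sets $E_1,\dots,E_I$ such that $\kappa=\alpha_{S_i}$ on $E_i$, where $\overline{E_i}\subset s(S_i)$ and $\Lh$ is trivial over $S_i$. By \ref{basic}(2), the compact sets $\alpha_{S_i}(\overline{E_i})$ cover each point at most $m$ times. So there are open sets $V_i$ with $\overline{E_i}\subset V_i\subset s(S_i)$ whose images lie in $O^+$ and still cover each point at most $m$ times.

Choose $f_i\in\mathcal C_c(V_i)_+$ such that $f=\sum_if_i$ equals $1$ near $\overline E$. Put $g_i=f_i\circ\alpha_{S_i}^{-1}$, and let $g\in\mathcal C_c(O^+)_+$ equal $1$ on the supports of the $g_i$. Since $\Lh$ is trivial over $S_i$, the elements $f_i$ and $g_i$ are Cuntz equivalent in $A$. Thus $f\precsim\bigoplus_ig_i$.

Pick vectors $\xi_1,\dots,\xi_I\in\mathbb C^m$ such that any $m$ or fewer of them are linearly independent, and let
\[
y=(\xi_1g_1^{1/2},\dots,\xi_Ig_I^{1/2})\in M_{m\times I}(\mathcal C_c(X)).
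\]
The matrices $y^*y$ and $\bigoplus_ig_i$ have the same kernel at every point of $X$. They therefore generate the same hereditary subalgebra of $M_I(\mathcal C_0(X))$. Consequently
\[
f\precsim y^*y\sim yy^*\precsim g\otimes1_m.
\]
By \cite[Proposition~2.4]{Ror1} there are $c_1,\dots,c_m\in A$ with $(f-\frac12)_+=\sum_lc_l^*gc_l$. Choose $\chi\in\mathcal C_c(X)$ with $0\le\chi\le1$, $\chi=1$ on $E$ and $f\chi=\chi$. Put $b_l=\sqrt2\,g^{1/2}c_l\chi^{1/2}$.
\end{proof}

\section{Large almost central matrix cones}\label{cones}

The aim of this section is Proposition~\ref{large}, which plays the part of \cite[4.11]{Win}. Without minimality, the remainder has to be small relative to several open sets at once, and some of them may be null for every finite invariant measure. The first lemma is arranged so that these sets can be handled one at a time.

By a \emph{finite subrelation} we mean an equivalence relation $X\subset\Eh\subset\G$ such that $\Eh\setminus X$ is tame. Its classes $[z]_\Eh$ have bounded size.

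\begin{lemma}\label{subrel}
Let $\Eh_0$ be a finite subrelation, let $Q\subset X$ and $M\subset\G$ be tame, and let $0<\delta\le1$. There is a finite subrelation $\Eh\supset\Eh_0$ such that $D=\{z:Mz\subset[z]_\Eh\}$ satisfies
\[
Q\setminus D\tr\delta\,(Q\cap D).
\]
This relation remains true when $\Eh$ is enlarged.
\end{lemma}

\begin{proof}
The last statement holds because $D$ grows with $\Eh$.

For $z\in Q$, let $\Lambda(z)$ be the $\Eh_0$-saturation of $Mz\cup\{z\}$. Call distinct points $z,z'\in Q$ adjacent if $\Lambda(z)$ meets $\Lambda(z')$. This defines a tame graph, with degrees bounded by some $\Delta\ge1$.

We shall find a tame family of disjoint finite \emph{clusters} in $Q$, with no edges between different clusters, whose union $Q_0$ satisfies $Q\setminus Q_0\tr\delta Q_0$. This suffices. For each cluster, merge the sets $\Lambda(z)$, with $z$ in the cluster, into a single class. The result is a finite subrelation $\Eh\supset\Eh_0$ with $Q_0\subset D$.

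Put $\beta=\delta/6$ and $\eta=\beta^2/(2\Delta)$. Apply \ref{tiles} to the edges of the graph together with the units over $Q$, and intersect the tiles with $Q$. For a tile $F$, let $\partial F$ be the set of points of $Q\setminus F$ adjacent to $F$. Every point of $Q$ lies in at least $N/2$ tiles, and it lies in $\partial F$ for at most $\Delta\eta N$ tiles $F$.

Run through the tiles greedily, treating at each stage a subfamily in which the sets $F\cup\partial F$ are disjoint. Keep a set $W$ of used points, initially empty. Accept $F$ if
\[
|\partial F|\le\beta\,|F\setminus W|.
\]
In that case, declare $F\setminus W$ a cluster and add $F\cup\partial F$ to $W$. Different clusters are then disjoint and not adjacent. Let $Q_1$ be their union, and from now on let $W$ denote the final used set.

Every point of $W\setminus Q_1$ lies in $\partial F$ for an accepted $F$. Spreading the mass of each such $\partial F$ evenly over the cluster of $F$ gives $W\setminus Q_1\tr\beta Q$.

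Every tile $F$ containing a point of $Q\setminus W$ was rejected, so $|F\setminus W|<|\partial F|/\beta$. Let each point of $Q\setminus W$ divide its unit mass equally among the tiles containing it. Let each tile $F$ divide what it receives equally among the points of $\partial F$. A point receives at most $2/(N\beta)$ from each of at most $\Delta\eta N$ tiles. Hence $Q\setminus W\tr\beta Q$, and altogether
\begin{equation}\label{small}
Q\setminus Q_1\tr2\beta Q.
\end{equation}

Among the points of $Q$ which neither lie in $Q_1$ nor are adjacent to it, choose a tame maximal independent set, and add its points as singleton clusters. The new union $Q_0$ contains or is adjacent to every point of $Q$. This gives the crude estimate $Q\tr(\Delta+1)Q_0$. By \eqref{small} we also have $Q\tr Q_0+\frac12Q$. Iterating this $t$ times and then using the crude estimate yields
\[
Q\tr2Q_0+2^{-t}(\Delta+1)Q_0\le3Q_0
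\]
for large $t$. Now \eqref{small} gives $Q\setminus Q_0\tr6\beta Q_0=\delta Q_0$.
\end{proof}

For tame sets $Q,O\subset X$, call $O$ \emph{abundant for} $Q$ if every orbit which meets $\overline Q$ meets $O$ in an infinite set.

\begin{lemma}\label{sparse}
Let $\G$ be recurrent, let $O$ be abundant for $Q$, and let $q\in\mathbb N$ and $\delta>0$. There is a compact $M\subset\G$ with the following property. If $R\subset X$ is tame and $|R\cap Mx|\le q$ for all $x$, then
\[
R\cap Q\tr\delta\,(O\setminus R),
\]
and $O\setminus R$ is abundant for $Q$.
\end{lemma}

\begin{proof}
Choose $\ell>q$ with $q/(\ell-q)\le\delta$. By \ref{basic}(1), every orbit meeting $\overline Q$ meets $\inn O$ in an infinite set. So $\overline Q$ is covered by the bases of finitely many towers, each with $\ell$ levels, all levels lying in $O$. We may take their bisections inside a compact symmetric set $M$.

Over any point $y$ of one of these bases, at least $\ell-q$ of the $\ell$ tower points lie in $O\setminus R$. Assign one of the towers to each $y\in R\cap Q$ in a tame way, and divide the unit mass at $y$ equally among those points. A point $u$ receives mass only from $R\cap Mu$, hence at most $q/(\ell-q)$ in total.

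An orbit meeting $\overline Q$ meets one of the bases in an infinite set, by recurrence. For each point $y$ of that set, $My$ meets $O\setminus R$. Since $M$ is compact, this produces infinitely many points of $O\setminus R$ in the orbit.
\end{proof}

\begin{prop}\label{large}
Let $\G$ be recurrent. Let $\Fh\subset\mathcal C_c(\G,\Lh)$ be a finite set of contractions, $\varepsilon>0$, $k\ge2$, and $L\subset\G$ compact. For $j=1,\dots,J$, let $C_j\subset V_j\subset X$ with $C_j$ compact and $V_j$ open.

Then there is a c.p.c.\ order zero map $\Phi:M_k\to A$ which sends diagonal matrices into $\mathcal C_c(X)$ and satisfies
\[
\|[\Phi(x),a]\|\le\varepsilon\|x\|\qquad(x\in M_k,\ a\in\Fh).
\]
Moreover, there are tame sets $E_j,O_j$ and open sets $O_j^+$ with $\overline{O_j}\subset O_j^+\subset V_j$ such that:
\begin{enumerate}
\item $\Phi(1)=1$ on $Lz$ for $z\in C_j\setminus E_j$;
\item $\Phi(e_{11})=1$ on $Lz$ for $z\in O_j^+$;
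\item $E_j\tr\frac13O_j$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: a finite subrelation.} Replace $L$ by a tame set containing it. Let $K$ be a tame symmetric set containing the supports of the elements of $\Fh$, and let $\Delta\ge1$ bound $|Kx|$. Choose an integer $h\ge2\Delta/\varepsilon$, and put
\[
M=L\cup KL\cup\dots\cup K^hL,\qquad\delta=\frac1{21k}.
\]
Choose tame sets $Q_j^0,Q_j^1,Q_j^2\subset V_j$ with $C_j\subset Q_j^0$ and $\overline{Q_j^e}\subset\inn Q_j^{e+1}$ for $e=0,1$.

Applying \ref{subrel} $3J$ times, we get one finite subrelation $\Eh$ such that, with $D=\{z:Mz\subset[z]_\Eh\}$ and $D_j^e=Q_j^e\cap D$,
\begin{equation}\label{deep}
Q_j^e\setminus D\tr\delta D_j^e\qquad(e=0,1,2).
\end{equation}
By \eqref{deep} and recurrence, $D_j^{e+1}$ is abundant for $Q_j^e$ for $e=0,1$.

Let $Y$ be the $\Eh$-saturation of $\bigcup_jQ_j^2$. For $x\in Y$, let $\theta(x)=\ell/h$, where $\ell\in\{0,\dots,h\}$ is maximal with $Kx\cup\dots\cup K^\ell x\subset[x]_\Eh$. This tame function has three properties:
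\begin{itemize}
\item $\theta(x)>0$ implies $Kx\subset[x]_\Eh$;
\item $|\theta(x)-\theta(y)|\le1/h$ for $(x,y)\in K\cap\Eh$;
\item $\theta=1$ on $Lz$ for $z\in D\cap Y$.
\end{itemize}

\emph{Step 2: towers.} Choose a tame transversal for $\Eh$ in $Y$. Partition it into finitely many nonempty tame sets $B_i$, each having a tower with index set $T_i$ over a neighbourhood of $\overline{B_i}$. We take the partition so fine that:
\begin{itemize}
\item $[z]_\Eh=T_iz$ for $z\in B_i$;
\item for $t\in T_i$, neither the value $\theta_i(t)=\theta(tz)$ nor the membership of $tz$ in any $D_j^2$ depends on $z\in B_i$;
\item for $a\in\Fh$, the matrix $a^{T_i}$ varies by at most $\varepsilon/4$ in norm on $B_i$.
\end{itemize}

Let $\iota_i$ be the $*$-homomorphism of the $i$th tower, restricted to the base $\inn B_i$. These homomorphisms have orthogonal images, and indices with $\theta_i(t)>0$ are interior. Regard $\theta_i$ as a diagonal matrix. The Schur test gives $\|[a^{T_i}(z),\theta_i]\|\le\Delta/h\le\varepsilon/2$ for $z\in B_i$. With \eqref{commutator} it follows that
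\begin{equation}\label{central}
\Big\|\Big[a,\sum_i\iota_i(\theta_i\otimes b_i)\Big]\Big\|\le\varepsilon\max_i\|b_i\|
\qquad(a\in\Fh,\ b_i\in A_{\inn B_i}).
\end{equation}

\emph{Step 3: grouping the classes.} Put $q_1=(k-1)\sum_i|T_i|$. Let $M_1$ be a compact set which serves in \ref{sparse}, with $q_1$ and $\delta$, for all pairs $(Q,O)=(Q_j^e,D_j^{e+1})$. Let $M'$ be a tame set containing $\Eh M_1M_1^{-1}\Eh$.

For each $i$, consider the $k$-element subsets of $B_i$ any two points of which are joined by an arrow of $M'$. Choose a tame maximal disjoint family of them, and call its members \emph{groups}. Let $R_1$ be the union of the classes $T_iz$ for which $z\in B_i$ lies in no group.

By maximality, a set $M_1x$ meets at most $k-1$ such classes for each $i$. So $|R_1\cap M_1x|\le q_1$ for all $x$. Hence $D_j^2\setminus R_1$ is abundant for $Q_j^1$, and
\begin{equation}\label{R1}
R_1\cap Q_j^0\tr\delta\,(D_j^1\setminus R_1).
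\end{equation}

\emph{Step 4: cutting off at the boundaries.} Order each group. Partition the set of first elements into finitely many tame sets $P$, each contained in one $B_i$ and each having a $k$-level tower over a neighbourhood of $\overline P$ which enumerates the groups. Denote its maps by $g_1=\mathrm{id},g_2,\dots,g_k$ and its sections by $v_1,\dots,v_k$, suppressing the dependence on $P$. Thus the group of $z\in P$ is $\{g_1z,\dots,g_kz\}$.

Let $W$ be the union of the compact sets $tg_l(\partial P)$, for $P\subset B_i$, $t\in T_i$ and $1\le l\le k$. By \ref{basic}(1), it meets each orbit in at most $q_2$ points, for some $q_2$. Let $M_2$ serve in \ref{sparse}, with $q_2$ and $\delta$, for all pairs $(Q_j^1,D_j^2\setminus R_1)$. Let $N\supset W$ be given by \ref{basic}(4) for $M_2$.

Remove a small tame open neighbourhood of $\partial P$ from each $P$. This leaves tame sets $P'$ with $\overline{P'}\subset\inn P$, and we may arrange that
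\[
R_2:=\bigcup tg_l(P\setminus P')\subset N.
\]
Put $R=R_1\cup R_2$ and $G_j=D_j^2\setminus R$. Then \ref{sparse} gives
\begin{equation}\label{R2}
R_2\cap Q_j^1\tr\delta G_j.
\end{equation}

\emph{Step 5: the map.} Choose $f_P\in\mathcal C_c(\inn P)$ with $0\le f_P\le1$ and $f_P=1$ on an open set $P^+\supset\overline{P'}$. The sets $g_l(\inn P)$, for $P\subset B_i$ and $1\le l\le k$, are disjoint open subsets of $B_i$. So we obtain c.p.c.\ order zero maps $\psi_i:M_k\to A_{\inn B_i}$ and $\Phi:M_k\to A$ by
\[
\psi_i(e_{ll'})=\sum_{P\subset B_i}v_lf_Pv_{l'}^*,\qquad
\Phi(x)=\sum_i\iota_i(\theta_i\otimes\psi_i(x)).
\]
The commutator estimate is \eqref{central}. The element $\Phi(e_{ll})$ is the function which takes the value $\theta_i(t)f_P(z)$ at $tg_lz$, for $z\in P\subset B_i$, and vanishes elsewhere.

Put
\[
E_j=(Q_j^0\setminus D)\cup(Q_j^0\cap R),\qquad O_j=\bigcup tP',\qquad O_j^+=\bigcup tP^+,
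\]
where the unions run over all $P\subset B_i$ and $t\in T_i$ with $tB_i\subset D_j^2$. For $z\in D\cap Y$, the set $Lz$ lies in $[z]_\Eh$ and $\theta=1$ on it. This proves (1) and (2).

It remains to prove (3). By \eqref{R2},
\[
D_j^1\setminus R_1\le G_j+(R_2\cap Q_j^1)\tr2G_j.
\]
So \eqref{R1} gives $R_1\cap Q_j^0\tr2\delta G_j$, and therefore
\[
D_j^0\le(D_j^1\setminus R_1)+(R_1\cap Q_j^0)\tr4G_j.
\]
By \eqref{deep}, $Q_j^0\setminus D\tr4\delta G_j$. Adding the three contributions to $E_j$, we get $E_j\tr7\delta G_j$. Finally, $tg_lz\mapsto tz$ is a tame $k$-to-one map from $G_j$ onto $O_j$. Hence $E_j\tr7\delta k\,O_j=\frac13O_j$.
\end{proof}

\section{Almost central dimension drop relations}\label{drop}

We now absorb the remainder $1-\Phi(1)$. It is spread over finitely many small towers by means of the function $p$ of \ref{amenable}, and comparison is applied in the base of each tower. The resulting pieces are kept apart by an extra matrix factor, as in \cite[5.5]{Win}.

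\begin{prop}\label{relations}
If $\G$ is recurrent, then $A$ satisfies the hypothesis of Proposition~\ref{criterion}.
\end{prop}

\begin{proof}
Fix $n$, $\Fh$ and $\varepsilon$. Let $K$ be a compact symmetric set containing the supports of the elements of $\Fh$, and let $\Delta$ bound $|Kx|$. Choose $\eta>0$ with $2\eta+\Delta\eta^{1/2}\le\varepsilon/3$. Take $p$ as in \ref{amenable} for $K$ and $\eta$, and put $L_0=\supp p$.

For $z_0\in s(L_0)$, take a tower with relatively compact bisections through the finite set $L_0z_0\cup KL_0z_0$. Shrink its base $V$ so that the following hold:
\begin{itemize}
\item the indices corresponding to $L_0z_0$ are interior;
\item for $z\in V$, every point of $L_0z$ has the form $tz$ with such an index $t$;
\item $\|a^T(z)-a^T(z_0)\|\le\eta$ for $z\in V$ and $a\in\Fh$.
\end{itemize}
Finitely many of the bases, say $V_1,\dots,V_J$, cover $s(L_0)$. Write $T_j$ and $\iota_j$ for the corresponding index sets and homomorphisms, and let $L$ be a compact set containing all their bisections.

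Choose $\rho_j\in\mathcal C_c(V_j)_+$ with $\sum_j\rho_j\le1$, and with equality on $s(L_0)$. Put $C_j=\supp\rho_j$. Let $\sigma_j\in M_{T_j}(\mathcal C_b(V_j))$ be the diagonal matrix with entries $z\mapsto p(tz,z)^{1/2}$. It vanishes at indices which are not interior.

Put $q=Jm$ and $k=nq$. Choose $0<\varepsilon'\le\varepsilon/(3q)$ so small that, for contractions $a$ and $e\ge0$, the bound $\|[a,e]\|\le\varepsilon'$ implies $\|[a,e^{1/2}]\|\le\varepsilon/3$. Let $\Phi,E_j,O_j,O_j^+$ be given by \ref{large} for these data, with $\varepsilon'$ in place of $\varepsilon$. Let $b_{j1},\dots,b_{jm}$ and $\chi_j$ be given by \ref{cuntz} for $E_j,O_j,O_j^+$. Define
\[
c_{jl}=b_{jl}\rho_j^{1/2}\in A_{V_j},\qquad
f_j=\sum_lc_{jl}^*c_{jl}=\rho_j\chi_j,\qquad
w_{jl}=\iota_j((1\otimes c_{jl})\sigma_j).
\]
By \ref{large}(2), $\Phi(e_{11})w_{jl}=w_{jl}$.

The element $F=\sum_{j,l}w_{jl}^*w_{jl}=\sum_j\iota_j(\sigma_j^2f_j)$ is the function
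\[
F(x)=\sum_zp(x,z)\sum_j\rho_j(z)\chi_j(z)\le1.
\]
Put $e=1-\Phi(1)$, and suppose $x\in r(K)$ and $e(x)\ne0$. If $p(x,z)\rho_j(z)>0$, then $z\in C_j$ and $x\in Lz$. So $z\in E_j$ by \ref{large}(1), and $\chi_j(z)=1$. It follows that $F(x)=1$. Hence
\begin{equation}\label{fill}
Fea=ea\qquad(a\in\Fh).
\end{equation}

Next we claim that
\begin{equation}\label{column}
\Big\|\sum_{j,l}[a,w_{jl}]^*[a,w_{jl}]\Big\|^{1/2}\le2\eta+\Delta\eta^{1/2}\le\varepsilon/3\qquad(a\in\Fh).
\end{equation}
Write $a^{T_j}$ as a constant matrix plus $y_j\in M_{T_j}(\mathcal C_b(V_j))$, where $\|y_j\|\le\eta$. By \eqref{commutator},
\[
[a,w_{jl}]=\iota_j\big(y_j(1\otimes c_{jl})\sigma_j\big)-\iota_j\big((1\otimes c_{jl})y_j\sigma_j\big)+\iota_j\big((1\otimes c_{jl})[a^{T_j},\sigma_j]\big).
\]
Regard each of the three terms as a column indexed by $(j,l)$. The scalar function $f_j$ commutes with $y_j$ and $\sigma_j$. So each of the first two columns $Z$ satisfies $Z^*Z\le\eta^2F\le\eta^2$.

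For the third column $Z$, let $\Oh$ be an orbit and $\xi\in\ell^2(\Oh)$. Then
\begin{align*}
\|\pi_\Oh(Z)\xi\|^2
&=\sum_j\sum_{z\in\Oh\cap V_j}f_j(z)\sum_{x\in T_jz}\Big|\sum_{y\in T_jz}a(x,y)\big(p(y,z)^{1/2}-p(x,z)^{1/2}\big)\xi(y)\Big|^2\\
&\le\Delta\sum_{(x,y)\in K}|\xi(y)|^2\sum_z|p(y,z)-p(x,z)|\ \le\ \Delta^2\eta\,\|\xi\|^2.
\end{align*}
Here we used the Cauchy--Schwarz inequality, $\sum_jf_j\le1$, and $|\sqrt\lambda-\sqrt\mu|^2\le|\lambda-\mu|$. This proves \eqref{column}.

Relabel the $w_{jl}$ as $w_1,\dots,w_q$. Identify $M_k$ with $M_n\otimes M_q$ so that $e_{11}\otimes1_q=\sum_{i\le q}e_{ii}$, and put
\[
\varphi(x)=\Phi(x\otimes1_q),\qquad v=\sum_{i=1}^q\Phi(e_{i1})w_ie^{1/2}.
\]
Since $\Phi$ has order zero and $\Phi(e_{11})w_i=w_i$, we have $\varphi(e_{11})v=v$ and $v^*v=Fe$. Thus $v$ is a contraction, and \eqref{fill} gives $(\varphi(1)+v^*v)a=a$ for $a\in\Fh$.

Finally,
\[
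[a,v]=\sum_i[a,\Phi(e_{i1})]w_ie^{1/2}+\sum_i\Phi(e_{i1})[a,w_i]e^{1/2}+\sum_i\Phi(e_{i1})w_i[a,e^{1/2}].
\]
The row $(\Phi(e_{i1}))_i$ and the column $(w_i)_i$ are contractions. The first and third sums have norm at most $\varepsilon/3$ by the choice of $\varepsilon'$, and so does the second by \eqref{column}. The commutator estimate for $\varphi$ is inherited from $\Phi$.
\end{proof}

\section{The main result and its consequences}\label{result}

It remains to put the pieces together. Recall that a subquotient is an ideal in a quotient, and that an elementary algebra is the algebra of compact operators on a nonzero Hilbert space.

\begin{theorem}\label{main}
Let $A$ be a separable nuclear $\Cs$-algebra with a $\Cs$-diagonal whose spectrum has finite covering dimension, and let $\G$ be the associated groupoid. The following are equivalent:
\begin{enumerate}
\item $A\cong A\otimes\Zh$;
\item $A$ has no elementary subquotient;
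\item no orbit of $\G$ has an isolated point.
\end{enumerate}
\end{theorem}

\begin{proof}
$\Zh$-stability passes to ideals and quotients \cite{TW1}, and it fails for elementary algebras. So (1) implies (2).

If an orbit $\Oh$ has an isolated point, then $\pi_\Oh(\mathcal C_0(X))$ contains a rank one projection. As $\pi_\Oh$ is irreducible, $\pi_\Oh(A)$ contains the compact operators as an ideal. So (2) implies (3).

The groupoid is amenable by \ref{amenable}. Hence (3) implies (1), by Propositions~\ref{relations} and \ref{criterion}.
\end{proof}

\begin{cor}\label{classif}
Let $A$ be a separable, simple, nonelementary, nuclear $\Cs$-algebra with a diagonal of finite-dimensional spectrum. Then $A$ is $\Zh$-stable, has nuclear dimension at most one, and satisfies the UCT. The unital algebras of this kind are classified by $\mathrm K$-theory and traces.
\end{cor}

\begin{proof}
$\Zh$-stability is Theorem~\ref{main}. For separable simple nuclear algebras, it implies nuclear dimension at most one \cite{CETWW,CE}. Separable nuclear algebras with a Cartan subalgebra satisfy the UCT \cite{BL}. The unital classification theorem \cite{CGSTW} applies under exactly these hypotheses.
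\end{proof}

In particular, the simple nuclear algebras constructed in \cite{Vil,Ror2,Tom}, which are not $\Zh$-stable, have no diagonal with finite-dimensional spectrum.

\begin{cor}\label{actions}
Let a countable group $\Gamma$ act freely and amenably on a second countable, locally compact Hausdorff space $X$ of finite covering dimension. Then $\mathcal C_0(X)\rtimes_r\Gamma$ is $\Zh$-stable if and only if no orbit has an isolated point. The same holds for crossed products twisted by a continuous circle-valued $2$-cocycle.
\end{cor}

\begin{proof}
The transformation groupoid is principal, \'etale and amenable.
\end{proof}

\begin{cor}\label{foliations}
Consider a smooth foliation of a second countable manifold, all of whose leaves have trivial holonomy, and suppose that its reduced $\Cs$-algebra is nuclear. This algebra is $\Zh$-stable if and only if no leaf is an embedded submanifold. In particular, this criterion applies to crossed products by free smooth actions of connected amenable Lie groups.
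\end{cor}

\begin{proof}
The algebra is stably isomorphic to that of the holonomy groupoid restricted to a complete transversal \cite{HS}. This groupoid is \'etale and principal, hence Hausdorff, and its unit space is a manifold. One of its orbits has an isolated point exactly when the corresponding leaf is embedded. Nuclearity and $\Zh$-stability are invariant under stable isomorphism \cite{TW1}, so Theorem~\ref{main} applies. For a free action of a connected Lie group, the holonomy groupoid is the transformation groupoid.
\end{proof}

\begin{rem}
According to the preprint \cite{OAI2}, every separable nuclear $\Zh$-stable $\Cs$-algebra has nuclear dimension at most one. Granting this, the conditions of Theorem~\ref{main} imply the same bound without simplicity. No other statement in this paper depends on \cite{OAI1,OAI2}.

The dimension hypothesis enters only through Lemma~\ref{position}. By \cite{GK} it cannot be omitted.
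\end{rem}

\end{document}
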